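\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\let\Re\relax \DeclareMathOperator{\Re}{Re}
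\let\Im\relax \DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Long time energy conservation and the optimal decay exponent\\ for damped waves under Schr\"odinger observability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Anantharaman and L\'eautaud, if the Schr\"odinger equation is observable from the damping region, then damped waves with smooth data decay like $t^{-1/2}$, for any bounded damping coefficient. The slowest known example decays like $t^{-2/3}$. We prove that the exponent $1/2$ is optimal. For each $\alpha>1/2$ we construct a smooth metric on the two-torus, arbitrarily close to the flat one, and an open set which observes the Schr\"odinger equation, but whose characteristic function does not damp waves at rate $t^{-\alpha}$. We also prove that $2/3$ is not the worst exponent on the flat two-torus, even for continuous damping. The proofs combine $(i)$ waves that keep their energy for a very long time, $(ii)$ Fourier analysis in time, relating such waves to the resolvent as in~\cite{BBR,Lea}, and $(iii)$ interference patterns vanishing to high order on the damping region.
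\end{abstract}

\begin{quote}\small
\textbf{Keywords.} Damped waves, polynomial decay, resolvent estimates, Schr\"odinger observability, quasimodes.

\textbf{2020 Mathematics Subject Classification:} 35L05, 35B40, 35Q41, 58J45, 93B07, 93D20.
\end{quote}
\tableofcontents

\section{Introduction and main results}

\subsection{Polynomial stability of damped waves and Schr\"odinger observability}

Let $(M,g)$ be a smooth closed connected Riemannian manifold, with Laplace--Beltrami operator $\Delta_g\leq0$, and let $b\in L^\infty(M;\R_+)$. We study the equation
\begin{equation}\label{e:dwe}
\pa_t^2u-\Delta_gu+b\,\pa_tu=0\quad\text{in }\R_+\times M,\qquad (u,\pa_tu)|_{t=0}=(u_0,u_1).
\end{equation}
Its energy $E(u(t))=\frac12\big(\|\nabla u(t)\|_{L^2}^2+\|\pa_tu(t)\|_{L^2}^2\big)$ satisfies
\begin{equation}\label{e:diss}
E(u(t))+\int_0^t\|\sqrt b\,\pa_tu(t')\|_{L^2}^2\,dt'=E(u(0)).
\end{equation}
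We write $(u,\pa_tu)(t)=e^{t\A}(u_0,u_1)$, where $\A(u,v)=(v,\Delta_gu-bv)$ generates a contraction semigroup on the space $\cH=(H^1(M)/\C)\times L^2(M)$, normed by $\|(u,v)\|_\cH^2=\|\nabla u\|_{L^2}^2+\|v\|_{L^2}^2$. When some geodesic never meets the damping region, one measures the decay of the energy for data with one more derivative.

\begin{definition}
Let $\alpha>0$. Solutions of~\eqref{e:dwe} \emph{decay at rate $t^{-\alpha}$} if there is $C>0$ such that
$$
E(u(t))^{1/2}\leq Ct^{-\alpha}\|(u_0,u_1)\|_{H^2\times H^1}\quad\text{for all }t\geq1,\ (u_0,u_1)\in H^2\times H^1.
$$
The Schr\"odinger equation is \emph{observable} from an open set $\omega\subset M$ if there are $T,C>0$ such that
$$
\|u_0\|_{L^2(M)}^2\leq C\int_0^T\|e^{it\Delta_g}u_0\|_{L^2(\omega)}^2\,dt\quad\text{for all }u_0\in L^2(M).
$$
\end{definition}

The two notions are related by the following result.

\begin{theorem}[Anantharaman and L\'eautaud~\cite{AL}]\label{t:AL}
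Assume that $b\geq c>0$ almost everywhere on an open set from which the Schr\"odinger equation is observable. Then $\|(ik-\A)^{-1}\|\leq Ck^2$ for $k\in\R$, $|k|\geq1$, and solutions of~\eqref{e:dwe} decay at rate $t^{-1/2}$.
\end{theorem}

The optimality of the exponent $1/2$ was left open in~\cite{AL}; see also Kleinhenz's problem~\cite{Kle24}. To our knowledge, the slowest example known under the assumptions of Theorem~\ref{t:AL} is the one found by Nonnenmacher in the appendix of~\cite{AL}. There, $b$ is the characteristic function of a strip in the flat torus, and the exact rate is $t^{-2/3}$. Our first result closes this gap. We write $\T=\R/2\pi\Z$ and denote by $g_0$ the standard flat metric on $\T^2$.

\begin{theorem}\label{t:main}
Let $\sigma\in(0,1)$. There exist a function $q\in C^\infty(\T^2;\R)$, which can be taken in any given neighborhood of $0$ in $C^\infty(\T^2)$, an open set $O\subset\T^2$ and a sequence $k_j\to+\infty$ such that the following holds for $g=(1+q)g_0$ and $b=\one_O$.
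\begin{enumerate}
\item The Schr\"odinger equation is observable from $O$.
\item We have $\|(ik_j-\A)^{-1}\|\geq\frac14k_j^{2-\sigma}$ for all $j$.
\item Solutions of~\eqref{e:dwe} do not decay at rate $t^{-\alpha}$ for any $\alpha>\frac1{2-\sigma}$.
\end{enumerate}
\end{theorem}

The examples extend to the products $\T^2\times\T^{d-2}$ with damping region $O\times\T^{d-2}$. Indeed, the Schr\"odinger group factorizes, and one may consider waves that are independent of the new variables. This gives the following corollary.

\begin{corollary}
In every dimension $d\geq2$, the exponent $1/2$ in Theorem~\ref{t:AL} cannot be replaced by any larger number.
\end{corollary}

\subsection{The flat torus}

On $(\T^2,g_0)$, every nonempty open set observes the Schr\"odinger equation~\cite{Jaf}, so Theorem~\ref{t:AL} applies to every continuous $b\not\equiv0$. The known examples suggest that $t^{-2/3}$ could be a universal rate there. Our second result shows that it is not.

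\begin{theorem}\label{t:flat}
There exist $\gamma>0$, a function $b\in C^0(\T^2;\R_+)$ equal to $1$ on a strip, and a sequence $k_j\to+\infty$ such that, for the flat metric,
$$
\|(ik_j-\A)^{-1}\|\geq\tfrac14k_j^{3/2+\gamma}\quad\text{for all }j.
$$
Solutions of~\eqref{e:dwe} do not decay at rate $t^{-\alpha}$ for any $\alpha>(3/2+\gamma)^{-1}$. In particular, they do not decay at rate $t^{-2/3}$.
\end{theorem}

\begin{remark}
In Theorem~\ref{t:main}, the metric and the damping depend on $\sigma$, and nothing is claimed for $\sigma=0$. The number $\gamma$ given by the proof of Theorem~\ref{t:flat} is very small. We do not determine the best universal exponent for the flat metric: we only show that it belongs to $[1/2,2/3)$.
\end{remark}

\subsection{Known decay rates}

\paragraph{Bounded damping in flat geometries.}
The rate $t^{-1/2}$ was first obtained on the square by Liu and Rao~\cite{LR}, and on partially rectangular domains by Burq and Hitrik~\cite{BH}. On the flat two-torus, Burq and Zworski~\cite{BZ19} proved Schr\"odinger observability from any set of positive measure. Nonnenmacher's example was shown to decay at rate $t^{-2/3}$ by Stahn~\cite{Sta}. For a coefficient vanishing like a power $\beta\geq0$ of the distance to a strip, the sharp exponent is $\frac{\beta+2}{\beta+3}\geq\frac23$, see~\cite{Kle19,DK}. The influence of the shape of the damping region is studied in~\cite{Sun,AK}. The recent preprint of Deng~\cite{Deng} concerns the exclusion of the endpoint on the standard flat two-torus.

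\paragraph{Unbounded or abstract damping.}
Kleinhenz and Wang~\cite{KW} showed that the exponent $\frac{\beta+2}{\beta+3}$ remains sharp for $-1<\beta<0$. It tends to $1/2$ as $\beta\to-1$, but these coefficients are unbounded and are not covered by Theorem~\ref{t:AL}. Optimality questions for abstract damping operators are treated in~\cite{CPSST}.

\subsection{Plan of the paper, ideas of proofs}

Our passage from approximate solutions to resolvent bounds follows the scheme used by L\'eautaud~\cite{Lea}, after Bony, Burq and Ramond~\cite{BBR}. One exhibits a wave of frequency $k$ which keeps its energy during a time $T$, and a Fourier transform in time turns this into a resolvent bound of size $T$ from below. In~\cite{Lea} the wave is a coherent state and $T\simeq\log k$. We need $T=k^{2-\sigma}$, whereas observability forces every free wave to reach the damping region within a time $O(k)$. The damping therefore has to act as an almost perfect mirror. In Section~\ref{s:transfer} we give a version of the scheme which allows for this: the approximate solution may have a large source term, provided that the source lies in the damping region and that the wave is very small there.

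Section~\ref{s:construction} contains the main construction. We superpose waves traveling along many thin strips which cross in a common disc. In this disc, their sum vanishes to high order on a lattice of mesh $\simeq k^{-1}$, and we put both the damping and the source near this lattice. A tiny perturbation of the metric, acting as a potential on each strip, compensates for the remaining error. The key point is that these potentials can be taken strictly monotone.

In Section~\ref{s:observability} we use this monotonicity to prove a resolvent estimate on the strips, uniformly in the frequency and in the width. The Plancherel theorem in time then gives observability, and Theorem~\ref{t:main} follows.

Section~\ref{s:flat} is devoted to Theorem~\ref{t:flat}. There the metric cannot be changed, and the zeros are produced by an auxiliary wave of high transverse frequency. This wave is then cut off by sources placed on its nodal set. The small absorption of a standing wave by absorbers located at its nodes is known in X-ray diffraction as the Borrmann effect~\cite{Bor}.

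Two classical lemmata are recalled in Appendix~\ref{s:app}.

\section{From long time energy conservation to lower resolvent bounds}\label{s:transfer}

In this section, $(M,g)$ and $b\in L^\infty(M;\R_+)$ are arbitrary, and unlabeled norms of functions are those of $L^2(M)$. The norm of the resolvent is set to $+\infty$ on the spectrum.

\begin{proposition}\label{p:transfer}
Let $k,T\geq1$, and let $\varphi\in H^2(M)$ satisfy $\|\varphi\|=1$ and $(\Delta_g+k^2)\varphi=\sqrt b\,h+f$, with
\begin{equation}\label{e:criterion}
k^2\|\sqrt b\,\varphi\|^2+\|h\|^2\leq\frac{k^2}{32T},\qquad\|f\|\leq\frac{k}{4T}.
\end{equation}
Then the solution of~\eqref{e:dwe} with data $(\varphi,ik\varphi)$ satisfies $E(u(T))\geq\frac14E(u(0))$, and $\|(ik-\A)^{-1}\|\geq T/4$. Moreover, if solutions decay at rate $t^{-\alpha}$, then $T^\alpha\leq Ck$, with $C$ independent of $k,T,\varphi$.
\end{proposition}

\begin{proof}
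Set $U_0=(\varphi,ik\varphi)$, $\mathcal E=\|U_0\|_\cH^2\geq k^2$ and $I(t)=(e^{t\A}U_0,e^{ikt}U_0)_\cH$. With $z=e^{ikt}\varphi$, we have
\begin{align*}
I'(t)&=(\pa_t^2u-\Delta_gu,\pa_tz)+(\pa_tu,\pa_t^2z-\Delta_gz)\\
&=-\big(\sqrt b\,\pa_tu,\,e^{ikt}(ik\sqrt b\,\varphi+h)\big)-(\pa_tu,e^{ikt}f).
\end{align*}
By~\eqref{e:diss}, $\int_0^\infty\|\sqrt b\,\pa_tu\|^2dt\leq\mathcal E$ and $\|\pa_tu\|^2\leq\mathcal E$. The Cauchy--Schwarz inequality and~\eqref{e:criterion} therefore give
\begin{equation}\label{e:I}
|I(t)-\mathcal E|\leq\frac{\mathcal E}4\Big(\sqrt{t/T}+t/T\Big),\qquad t\geq0.
\end{equation}
In particular $|I(T)|\geq\mathcal E/2$, which is the first statement.

Next, set $\mathsf R=(T^{-1}+ik-\A)^{-1}$. By~\eqref{e:I},
$$
\big|(\mathsf RU_0,U_0)_\cH\big|=\Big|\int_0^\infty e^{-t/T}I(t)\,dt\Big|\geq\frac{\mathcal ET}2 .
$$
Hence $T/2\leq\|\mathsf R\|\leq T$. The resolvent identity yields $\|\mathsf R\|\leq\|(ik-\A)^{-1}\|(1+\|\mathsf R\|/T)\leq2\|(ik-\A)^{-1}\|$, which proves the second statement.

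Finally, elliptic regularity gives $\|U_0\|_{H^2\times H^1}\leq Ck^2$. Decay at rate $t^{-\alpha}$ thus implies $k^2/8\leq E(u(T))\leq CT^{-2\alpha}k^4$.
\end{proof}

\section{Crossing waves on a perturbed torus}\label{s:construction}

We first construct, in Section~\ref{s:profiles}, a model for the crossing region. We then define the metric in Section~\ref{s:metric}, and the approximate solutions in Section~\ref{s:quasimodes}. From now on, $\Delta$ and all norms refer to the flat metric, unless otherwise stated.

\subsection{Directions and profiles}\label{s:profiles}

Fix $m\geq3$, and let $R^2$ be a product of $m$ distinct primes congruent to $1$ modulo $4$. The circle of radius $R$ contains exactly $2D$ points $\pm\xi_1,\dots,\pm\xi_D$ of $\Z^2$, where $D=2^{m+1}$. They are primitive, and none of them lies on a coordinate axis. We set $\theta_i=\xi_i/R$ and denote by $\nu_i$ the rotation of $\theta_i$ by $\pi/2$. With $e=(0,1)$, we have $e\cdot\nu_i\neq0$ for all $i$. We also write
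$$
a(t)=(1-t^2)_+^5\in C^4(\R),\qquad X_iG(t)=\int_\R G(s\theta_i+t\nu_i)\,ds .
$$

\begin{lemma}\label{l:profiles}
There exist nonzero real numbers $c_1,\dots,c_D$, a function $G\in C^2(\R^2;\R)$ vanishing for $|y|\geq1$, and functions $V_i\in C^\infty(\R;\R)$ with $|V_i'|\geq1$, such that
\begin{gather}
\Big|\sum_{i=1}^Dc_i\,a(y\cdot\nu_i)\cos(\xi_i\cdot z)\Big|\leq C|z|^{D-10}\quad\text{for }|y|\leq1,\ |z|\leq1,\label{e:vanishing}\\
X_iG=c_i(a''-V_ia)\quad\text{on }\R,\qquad i=1,\dots,D.\label{e:xray}
\end{gather}
\end{lemma}

\begin{proof}
Homogeneous polynomials of degree $D-2$ on $\R^2$ form a space of dimension $D-1$. Hence there is a nontrivial relation $\sum_ic_iP(\theta_i)=0$, valid for all of them. Testing it on $P(\theta)=\prod_{l\neq i,i'}\theta\cdot\nu_l$ shows that $c_i=0$ implies $c_{i'}=0$. So no $c_i$ vanishes. Since $|\theta_i|=1$ and $D$ is even, the relation holds for every even polynomial of degree at most $D-2$.

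For $|y|\leq1$, the term of order $2n$ in the Taylor expansion in $z$ of the sum in~\eqref{e:vanishing} is a multiple of
$$
\sum_ic_i\big(1-(y\cdot\nu_i)^2\big)^5(z\cdot\theta_i)^{2n}.
$$
It vanishes as long as $10+2n\leq D-2$. This proves~\eqref{e:vanishing}.

Let $A$ be the multiple of $(1-|y|^2)_+^{9/2}$ such that $X_iA=a$. Then $\Delta A\in C^2(\R^2)$, and
$$
X_i(\Delta A)=a'',\qquad X_i\big((e\cdot y)A\big)(t)=(e\cdot\nu_i)\,t\,a(t).
$$
Choose $\vartheta\in C^\infty(\R^2;\R)$ equal to $c_i$ near the points $\pm\nu_i$, for each $i$. The function $X_i(\vartheta\Delta A)$ is smooth on $(-1,1)$, as the substitution $s=\sqrt{1-t^2}\,s'$ shows. It equals $c_ia''$ near $t=\pm1$, because the corresponding chords of the unit disc are close to $\pm\nu_i$. Therefore
$$
V_i^0=\frac{c_ia''-X_i(\vartheta\Delta A)}{c_ia}\in C_c^\infty((-1,1)).
$$
For any $K>0$, Identity~\eqref{e:xray} now holds with
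$$
G=\vartheta\Delta A+K(e\cdot y)A,\qquad V_i(t)=V_i^0(t)-K\,\frac{e\cdot\nu_i}{c_i}\,t .
$$
Taking $K$ large enough gives $|V_i'|\geq1$ for all $i$.
\end{proof}

\subsection{The metric and the observation set}\label{s:metric}

Let $\ell=2\pi R$, and let $\Gamma_i=\{s\theta_i:s\in\R/\ell\Z\}\subset\T^2$. These are simple closed geodesics of $g_0$, pairwise transverse, and all passing through $0$. Let $H$ be the finite union of the horizontal circles $\{x_2=\mathrm{const}\}$ which contain an intersection point of two of the $\Gamma_i$.

For each $i$, we choose a closed interval $I_i\subset\R/\ell\Z$ such that the arc $I_i\theta_i$ does not meet $H$, and a nonnegative function $\chi_i\in C^\infty(\R/\ell\Z)$ supported in $I_i$, with mean value $1$. There are $d\in(0,1)$ and $C_*>0$ such that the following holds for all sufficiently small $\rho>0$:
\begin{enumerate}
\item[(a)] the map $(s,t)\mapsto s\theta_i+t\nu_i$ embeds $(\R/\ell\Z)\times[-\rho,\rho]$ in $\T^2$; we call its image $C_i$, and use $(s,t)$ as coordinates on it;
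\item[(b)] the rectangle $L_i=\{s\in I_i\}\subset C_i$ is at distance at least $d$ from $H$, and does not meet $C_l$ for $l\neq i$;
\item[(c)] for $l\neq i$, the set $C_i\cap C_l$ is contained in $H_\rho=\{\dist(\cdot,H)\leq C_*\rho\}$, and $C_*\rho\leq d/2$.
\end{enumerate}
The value of $\rho$ is fixed in Proposition~\ref{p:obs}. For $j\geq1$ we set
$$
x^j=4^{-j}\rho\,e,\qquad t_{ij}=x^j\cdot\nu_i,\qquad r_j=\frac{4^{-j}\rho}{10}\min_i|e\cdot\nu_i| .
$$
For each $i$, the intervals $[t_{ij}-3r_j,t_{ij}+3r_j]$ are pairwise disjoint subsets of $(-\rho,\rho)\setminus\{0\}$. We define, inside $C_i$, the strips and their flanks
$$
K_{ij}=\{|t-t_{ij}|\leq r_j\},\qquad F_{ij}=\{r_j<|t-t_{ij}|<2r_j\}.
$$
The disc $\Omega_j=\{|x-x^j|<r_j\}$ is contained in $K_{ij}$ for every $i$, and by (b) it meets none of the rectangles $L_i$. The observation set is the open set
$$
\omega=\T^2\setminus\Big(\bigcup_i\Gamma_i\cup\bigcup_{i,j}K_{ij}\Big).
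$$
By (c), we have
\begin{equation}\label{e:flank}
F_{ij}\subset\omega\cup H_\rho .
\end{equation}

Finally, let $\chi_0\in C_c^\infty((-3,3))$ be equal to $1$ on $[-2,2]$. We define functions $W_{ij}$, supported in $L_i$, and the conformal factor by
\begin{equation}\label{e:q}
W_{ij}(s,t)=r_j^{-2}\chi_i(s)\,(\chi_0V_i)\Big(\frac{t-t_{ij}}{r_j}\Big),\qquad q=-\sum_{j\geq1}k_j^{-2}\sum_{i=1}^DW_{ij}.
\end{equation}
The functions $W_{ij}$ do not depend on the numbers $k_j$, which are chosen in Section~\ref{s:end}. If the $k_j$ are large enough, then $q$ is smooth, lies in any given neighborhood of $0$ in $C^\infty$, and satisfies $|q|\leq1/2$. For $g=(1+q)g_0$ we then have
\begin{equation}\label{e:conformal}
(1+q)(\Delta_g+\lambda)=\Delta+\lambda+\lambda q,\qquad\text{and}\qquad q=-k_j^{-2}W_{ij}\ \text{ on }K_{ij}\cup F_{ij}.
\end{equation}

\subsection{Approximate solutions}\label{s:quasimodes}

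\begin{proposition}\label{p:quasimode}
Fix $j\geq1$. There is $C_j>0$ such that, for every large integer $N$, the following holds with $k=NR$ and $\delta=k^{-1/(D-8)}$. There exist an open set $B\subset\Omega_j$ and a function $\varphi\in C^2(\T^2)$, supported in $\bigcup_iK_{ij}$, such that $\|\varphi\|\geq C_j^{-1}$ and
$$
\Big(\Delta+k^2-\sum_iW_{ij}\Big)\varphi=h+f,
$$
where $h$ vanishes outside $B$, and
$$
k\|\varphi\|_{L^2(B)}+\|h\|\leq C_j\delta^{-1},\qquad\|f\|\leq C_jk^{-1}\delta^{-1}.
$$
\end{proposition}

\begin{proof}
Constants in this proof may depend on $j$, but not on $N$. We write $r=r_j$, $P=\Delta+k^2-\sum_iW_{ij}$ and $G_j(x)=\ell r^{-3}G((x-x^j)/r)$. The function $G_j$ vanishes outside $\Omega_j$.

\step{Step 1: one wave on each strip.}
On $C_i$, set $a_i(t)=c_i\,a((t-t_{ij})/r)$. Since $\chi_i$ has mean value $1$, Identity~\eqref{e:xray} says that, for each $t$, the function $s\mapsto G_j-a_i''+W_{ij}a_i$ has mean value zero on $\R/\ell\Z$. Hence
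$$
e_i(s,t)=\frac12\int_0^s\big(G_j-a_i''+W_{ij}a_i\big)(s',t)\,ds'
$$
defines a $C^2$ function on $\T^2$, supported in $K_{ij}$ and independent of $N$. We set
$$
\varphi_i=a_i(t)\cos(ks)+k^{-1}e_i(s,t)\sin(ks).
$$
This is well defined, since $ks=N\xi_i\cdot x$ modulo $2\pi$. By (b), $W_{lj}=0$ on $C_i$ for $l\neq i$. We thus obtain
\begin{equation}\label{e:phii}
P\varphi_i=G_j\cos(N\xi_i\cdot x)+k^{-1}(\Delta e_i-W_{ij}e_i)\sin(ks).
\end{equation}

\step{Step 2: moving the source to a lattice.}
Let $\Theta_0\in C_c^\infty(\{|z|<1\})$ be radial, nonnegative and nonzero. The Fourier coefficient at $\xi$ of the function $\sum_{n\in2\pi\Z^2}\delta^{-2}\Theta_0((z-n)/\delta)$ only depends on $\delta|\xi|$, and it has a positive limit as $\delta\to0$. We may therefore multiply this function by a bounded constant to obtain a function $\Theta$ on $\T^2$ whose Fourier coefficients on the circle $|\xi|=R$ all equal $1/2$. We have $\|\Theta\|\leq C\delta^{-1}$.

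The function $\Theta-\sum_i\cos(\xi_i\cdot z)$ has no frequency on that circle. So there is $\Psi\in C^\infty(\T^2)$ such that
$$
(\Delta+R^2)\Psi=\Theta-\sum_i\cos(\xi_i\cdot z),\qquad\|\Psi\|_{L^\infty}+\|\Psi\|_{H^2}\leq C\delta^{-1}.
$$
We set $\varphi_0(x)=N^{-2}G_j(x)\Psi(Nx)$. Since the $W_{ij}$ vanish on $\Omega_j$,
\begin{equation}\label{e:phi0}
P\varphi_0=G_j\Big(\Theta(Nx)-\sum_i\cos(N\xi_i\cdot x)\Big)+O_{L^2}(k^{-1}\delta^{-1}).
\end{equation}
Now define
$$
\varphi=\sum_{i=0}^D\varphi_i,\qquad h=G_j\,\Theta(N\,\cdot),\qquad B=\{x\in\Omega_j:\dist(Nx,2\pi\Z^2)<\delta\}.
$$
Then $h=0$ outside $B$ and $\|h\|\leq C\delta^{-1}$. The bound on $f=P\varphi-h$ follows from~\eqref{e:phii} and~\eqref{e:phi0}.

\step{Step 3: size of $\varphi$.}
On $L_1$ we have $\varphi=\varphi_1$, whence $\|\varphi\|\geq C^{-1}$ for $N$ large. For $x\in B$, write $y=(x-x^j)/r$ and $Nx=z$ modulo $2\pi\Z^2$, with $|y|<1$ and $|z|<\delta$. By~\eqref{e:vanishing}, and since $k^{-1}=\delta^{D-8}$,
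$$
\varphi(x)=\sum_ic_i\,a(y\cdot\nu_i)\cos(\xi_i\cdot z)+O(k^{-1})=O(\delta^{D-10}).
$$
The measure of $B$ is at most $\pi\delta^2$. Hence $k\|\varphi\|_{L^2(B)}\leq Ck\delta^{D-9}=C\delta^{-1}$.
\end{proof}

\section{From resolvent estimates on thin cylinders to observability}\label{s:observability}

At frequency $\sqrt\lambda$, the perturbation~\eqref{e:q} acts on $K_{ij}$ as the potential $\lambda k_j^{-2}W_{ij}$, which becomes arbitrarily large as $\lambda\to+\infty$. We show in Section~\ref{s:cylinder} that a monotone potential of any size is harmless. We then sum over the strips in Section~\ref{s:sum}, and conclude in Section~\ref{s:end}.

\subsection{A cylinder with a monotone potential}\label{s:cylinder}

\begin{proposition}\label{p:cylinder}
Let $\chi\in C^\infty(\R/\ell\Z)$ be nonnegative with mean value $1$, and let $V\in C^\infty([-2,2];\R)$ satisfy $|V'|\geq1$. There are $c_0,C_0>0$ such that, for all $r\in(0,1]$, $\eta\in[0,c_0r^4]$, $\lambda\geq0$ and $u\in H^2((\R/\ell\Z)\times(-2r,2r))$, we have
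$$
\|u\|_{L^2(|t|<r)}\leq C_0\|u\|_{L^2(r<|t|<2r)}+C_0\|F\|_{L^2(|t|<2r)},
$$
where $F=\big(\pa_s^2+\pa_t^2+\lambda-\lambda\eta r^{-2}\chi(s)V(t/r)\big)u$.
\end{proposition}

\begin{proof}
Constants in this proof depend only on $\ell,\chi,V$. We replace $t$ by $rt$ and set $\Phi=\lambda\eta$. The equation becomes
$$
\cL u=r^2F\ \text{ for }|t|<2,\qquad\cL=\pa_t^2+r^2(\pa_s^2+\lambda)-\Phi\chi(s)V(t).
$$
We have to prove that $\|u\|_{L^2(|t|<1)}\leq C\cN$, where $\cN=\|u\|_{L^2(1<|t|<2)}+\|F\|_{L^2(|t|<2)}$. Changing $t$ into $-t$ if necessary, we assume $V'\geq1$. We extend $V$ to a smooth nondecreasing function on $\R$, with $V'=0$ for $|t|\geq3$. Below, norms and integrals are over $(\R/\ell\Z)\times\R$.

\step{Step 1: regularization in $t$.}
Let $\psi\in C_c^\infty((-2,2))$ be equal to $1$ on $[-1,1]$. Set $\Lambda=C_1(1+\sqrt\Phi)$, with $C_1\geq1$ to be chosen, and
$$
Sf(t)=(\pa_t+\Lambda)^{-1}f(t)=\int_{-\infty}^te^{-\Lambda(t-t')}f(t')\,dt',\qquad w=S(\psi u).
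$$
Then $w=0$ for $t\leq-2$, $\pa_tw=-\Lambda w$ for $t\geq2$, and
\begin{equation}\label{e:psiu}
\|\psi u\|^2=\|\pa_tw\|^2+\Lambda^2\|w\|^2 .
\end{equation}
We have $(\pa_t+\Lambda)\cL w=\cL(\psi u)-\Phi\chi V'w$ and $\cL(\psi u)=r^2\psi F+2\pa_t(\psi'u)-\psi''u$. Hence
$$
\cL w=2\psi'u+S\big(r^2\psi F-\psi''u-2\Lambda\psi'u\big)-\Phi S(\chi V'w).
$$
If $f$ is supported in $\{|t|\leq3\}$, then $\|\langle t\rangle Sf\|\leq C\Lambda^{-1}\|f\|$ by Young's inequality. Setting
$$
\cY^2=\|\pa_tw\|^2+\Phi\int\chi V'|w|^2,
$$
we deduce that
\begin{equation}\label{e:Lw}
\|\langle t\rangle\cL w\|\leq C\cN+CC_1^{-1}\cY,
\end{equation}
with $C$ independent of $C_1$.

\step{Step 2: a multiplier in $t$.}
We use a multiplier of Morawetz type. Integration by parts gives
$$
-\Re\big(\cL w,\,2(t-4)\pa_tw+w\big)=2\|\pa_tw\|^2+\Phi\int(4-t)\chi V'|w|^2\geq\cY^2 ,
$$
the contribution of $r^2(\pa_s^2+\lambda)$ being zero. Since $w=0$ for $t\leq-2$, Hardy's inequality gives $\|\langle t\rangle^{-1}w\|\leq C\|\pa_tw\|$. The left-hand side is therefore at most $C\|\langle t\rangle\cL w\|\,\cY$. We now fix $C_1$ large enough, and~\eqref{e:Lw} yields $\cY+\|\cL w\|\leq C\cN$.

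On $\{|t|\leq2\}$, we have $V'\geq1$ and the Poincar\'e inequality. On $\{t\geq2\}$, we have $(1+\Phi)|w|^2\leq|\pa_tw|^2$. Altogether,
\begin{equation}\label{e:step2}
\|\cL w\|^2+\|\pa_tw\|^2+\|w\|^2+\Phi\int\chi|w|^2\leq C\cN^2 .
\end{equation}
In view of~\eqref{e:psiu}, it remains to prove that $\Phi\|w\|^2\leq C\cN^2$.

\step{Step 3: multipliers in $s$.}
Let $\zeta$ be an $\ell$-periodic primitive of $1-\chi$. Computing $\Re(\cL w,2\zeta\pa_sw)$, we find
\begin{align*}
r^2\int(1-\chi)\big(\lambda|w|^2+|\pa_sw|^2\big)={}&\int(1-\chi)|\pa_tw|^2+\Phi\int(\zeta\chi)'V|w|^2\\
&-2\Re(\cL w,\zeta\pa_sw).
\end{align*}
Computing $\Re(\cL w,\chi w)$ and using~\eqref{e:step2}, we also find
$$
r^2\int\chi|\pa_sw|^2\leq r^2\lambda\int\chi|w|^2+C\big(\cN^2+\Phi\|w\|^2\big).
$$
Together with~\eqref{e:step2}, these two relations give
$$
r^2\lambda\|w\|^2+r^2\|\pa_sw\|^2\leq2r^2\lambda\int\chi|w|^2+C\big(\cN^2+\Phi\|w\|^2+\cN\|\pa_sw\|\big).
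$$
We bound $C\cN\|\pa_sw\|$ by $r^2\|\pa_sw\|^2+C'r^{-2}\cN^2$, and multiply by $\eta r^{-2}$. This yields
$$
\Phi\|w\|^2\leq2\Phi\int\chi|w|^2+C\eta r^{-4}\cN^2+C\eta r^{-2}\Phi\|w\|^2 .
$$
If $\eta\leq c_0r^4$ with $c_0$ small, the last term is absorbed, and~\eqref{e:step2} concludes the proof.
\end{proof}

\subsection{Observability on the perturbed torus}\label{s:sum}

From now on, $c_0$ and $C_0$ are constants for which Proposition~\ref{p:cylinder} holds for all the pairs $(\chi_i,V_i)$. They do not depend on $\rho$.

\begin{proposition}\label{p:obs}
There is a small $\rho>0$ with the following property. If $q$ is smooth, $|q|\leq1/2$ and $k_j^{-2}\leq c_0r_j^4$ for all $j$, then the Schr\"odinger equation on $(\T^2,g)$ is observable from $\omega$.
\end{proposition}

\begin{proof}
Constants in this proof are independent of $\rho$, of $\lambda$ and of the $k_j$. Let $\lambda\geq0$, $u\in H^2(\T^2)$ and $F=(\Delta+\lambda+\lambda q)u$. By~\eqref{e:conformal}, Proposition~\ref{p:cylinder} applies on each $K_{ij}\cup F_{ij}$, with $r=r_j$ and $\eta=k_j^{-2}$. Every point belongs to at most $D$ of these sets, and the curves $\Gamma_i$ have measure zero. Summing over $i,j$ and using~\eqref{e:flank}, we obtain
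\begin{equation}\label{e:sum}
\|u\|^2\leq\|u\|_{L^2(\omega)}^2+\sum_{i,j}\|u\|_{L^2(K_{ij})}^2\leq C\Big(\|u\|_{L^2(\omega)}^2+\|u\|_{L^2(H_\rho)}^2+\|F\|^2\Big).
\end{equation}

By (b), $q$ vanishes at distance less than $d$ from $H$. Near each circle of $H$, we expand $u$ in Fourier series in $x_1$ and apply Lemma~\ref{l:1d} to each coefficient. This gives
$$
\int_\T|u(x_1,x_2)|^2dx_1\leq C\big(\|u\|^2+\|F\|^2\big)
$$
on every horizontal circle at distance at most $d/2$ from $H$. Hence $\|u\|_{L^2(H_\rho)}^2\leq C\rho(\|u\|^2+\|F\|^2)$, and this term can be absorbed in~\eqref{e:sum} if $\rho$ is small enough. Since $|q|\leq1/2$, we have proved, now with the norms of $g$, that
$$
\|u\|_{L^2}^2\leq C\|(\Delta_g+\lambda)u\|_{L^2}^2+C\|u\|_{L^2(\omega)}^2\qquad\text{for all }\lambda\geq0.
$$
For $\lambda<0$ we have $\|\Delta_gu\|_{L^2}\leq\|(\Delta_g+\lambda)u\|_{L^2}$, so the estimate holds for all $\lambda\in\R$. We conclude with Lemma~\ref{l:plancherel}.
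\end{proof}

\subsection{End of the proof of Theorem~\ref{t:main}}\label{s:end}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We choose $D$ so large that $2/(D-8)<\sigma$, and then $\rho$ as in Proposition~\ref{p:obs}. For each $j$, we apply Proposition~\ref{p:quasimode} with a large integer $N_j$. This gives $k_j=N_jR$, $\delta_j$, $B_j$, $\varphi_j$, $h_j$ and $f_j$. The integers $N_j$ can be chosen independently of one another. We take them so large that $q$ is as small as required and that the assumptions of Proposition~\ref{p:obs} hold. We set
$$
O=\omega\cup\bigcup_{j\geq1}B_j,\qquad b=\one_O .
$$
Since $\omega\subset O$, the first statement follows from Proposition~\ref{p:obs}.

The support of $\varphi_j$ lies in $\bigcup_iK_{ij}$, so it does not meet $\omega$. For $j'\neq j$ and any $i$, the set $B_{j'}$ is contained in $K_{ij'}$, which is disjoint from $K_{ij}$. Hence $b\varphi_j=\one_{B_j}\varphi_j$. By~\eqref{e:conformal}, and since $q=0$ and $b=1$ on $B_j$,
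$$
(\Delta_g+k_j^2)\varphi_j=\sqrt b\,h_j+(1+q)^{-1}f_j .
$$
We normalize $\varphi_j$ in $L^2$ for the metric $g$. The left-hand sides in~\eqref{e:criterion} are then bounded by $C_j'\delta_j^{-2}$ and $C_j'k_j^{-1}\delta_j^{-1}$ respectively, where $C_j'$ does not depend on the sequence $(N_j)$. For $T=k_j^{2-\sigma}$, the right-hand sides are $k_j^\sigma/32$ and $k_j^{\sigma-1}/4$. Since $\delta_j^{-2}=k_j^{2/(D-8)}$, Condition~\eqref{e:criterion} holds if each $N_j$ is large enough.

Proposition~\ref{p:transfer} now gives the second statement. It also shows that decay at rate $t^{-\alpha}$ implies $k_j^{(2-\sigma)\alpha}\leq Ck_j$ for all $j$, that is, $\alpha\leq1/(2-\sigma)$.
\end{proof}

\section{Slow decay on the flat torus}\label{s:flat}

This section is independent of Sections~\ref{s:construction} and~\ref{s:observability}, and does not use their notation. We deduce Theorem~\ref{t:flat} from the following statement, in which no damping coefficient appears.

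\begin{proposition}\label{p:flat}
There is $\gamma_0>0$ such that, for every open interval $J\subset(0,1)$, there are arbitrarily large $k$ and nonzero real functions $u\in H^2(\T^2)$, with compact support in $J\times\T$, satisfying
\begin{equation}\label{e:cost}
\int|u||F|+\frac1k\int|F|^2\leq k^{-1/2-\gamma_0}\|u\|^2,\qquad F=(\Delta+k^2)u .
\end{equation}
\end{proposition}

We work in rescaled variables. Given an integer $n\geq1$ and $\nu\in[0,1]$, we set $k^2=n^2+2n\nu^2$, $X=\sqrt{2n}\,x_1$, $y=x_2$ and $\cP=(2n)^{-1}(\Delta+k^2)$. Then
$$
\cP(e^{iny}a)=e^{iny}\cS a,\qquad\cS=\pa_X^2+i\pa_y+\frac1{2n}\pa_y^2+\nu^2 .
$$
The left-hand side of~\eqref{e:cost} is at most $2\sqrt{2n}\,\cC(u)$, where
$$
\cC(u)=\int\big(|u||\cP u|+|\cP u|^2\big)\,dX\,dy .
$$
We first show that a bounded solution of $\cS a=0$ can be cut off at a small cost $\cC$.

\subsection{Cutting off a bounded wave}

\begin{lemma}\label{l:cutoff}
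There are absolute constants $A_0,C$ with the following property. Let $B\geq2$ and $n\geq B^{A_0}$. Let $a$ be a smooth solution of $\cS a=0$ on $(-\infty,0]\times\T$, whose derivatives of order $0$ to $4$ are bounded by $B$. Then there is a smooth real function $u$ on $(-\infty,0]\times\T$, equal to $\Re(e^{iny}a)$ near $X=0$ and vanishing for $X\leq-B^{A_0}$, such that $\cC(u)\leq C/B$.
\end{lemma}

\begin{proof}
The proof has two steps.

\step{Step 1: a source in quadrature with the wave.}
Set $\varsigma=B^{-2}$ and $\Lambda=B^3$, and let $N\geq1$ be an integer to be chosen. Fix a nonzero, nonnegative $\beta\in C_c^\infty((0,1))$, and put $\beta_l(X)=\beta(l+X/\Lambda)$ for $1\leq l\leq N$. We define a real function $\varrho$, equal to $0$ for $X\leq-N\Lambda$, by
$$
\pa_X\varrho=\frac1N\sum_{l=1}^N\frac{c_l(y)\beta_l(X)}{|a|^2+\varsigma^2},\qquad c_l(y)=\Big(\int\frac{\beta_l(X)\,dX}{|a(X,y)|^2+\varsigma^2}\Big)^{-1}\leq\frac{CB^2}\Lambda .
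$$
For every $y$, the function $\varrho$ increases by exactly $1/N$ on each interval $[-l\Lambda,-(l-1)\Lambda]$. In particular $0\leq\varrho\leq1$, and $\varrho=1$ near $X=0$. Moreover, the derivatives of order $1$ to $4$ of $N\varrho$ are bounded by a fixed power of $B$. Hence there is an absolute constant $C_0$ such that
$$
h:=\cS(\varrho a)=a\,\pa_X^2\varrho+2\,\pa_X\varrho\,\pa_Xa+ia\,\pa_y\varrho+\frac1{2n}\big(a\,\pa_y^2\varrho+2\,\pa_y\varrho\,\pa_ya\big)
$$
and its derivatives of order at most $2$ are bounded by $B^{C_0}/N$. We fix
$$
\tau=B^{-C_0-5},\qquad N=\lceil B^{4C_0+14}\rceil .
$$
In the rest of the proof, $O(B^*/n)$ denotes a term supported in $\{-N\Lambda\leq X\leq0\}$ and bounded by $1/n$ times a fixed power of $B$. For $A_0$ large, all such terms contribute $O(1/B)$ to the integrals below, and $N\Lambda\leq B^{A_0}$.

Since $\varrho$ is real, we have $\Re(\bar ah)=\pa_X(|a|^2\pa_X\varrho)+O(B^*/n)$. Writing $\frac{|a|^2}{|a|^2+\varsigma^2}=1-\frac{\varsigma^2}{|a|^2+\varsigma^2}$, and using $2\varsigma|a|\leq|a|^2+\varsigma^2$, we get
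$$
\big|\pa_X(|a|^2\pa_X\varrho)\big|\leq\frac1N\sum_lc_l|\beta_l'|+\varsigma B\,\pa_X\varrho .
$$
Integrating, we obtain
\begin{equation}\label{e:quadrature}
\int|\Re(\bar ah)|\,dX\,dy\leq C/B .
\end{equation}

\step{Step 2: moving the source to the nodal set.}
Where $a\neq0$, define $\phi$ modulo $2\pi$, and real functions $h_1,h_2$, by
$$
e^{i\phi}=e^{iny}a/|a|,\qquad h_1+ih_2=\bar ah/|a| .
$$
Then $\Re(e^{iny}a)=|a|\cos\phi$ and $\Re(e^{iny}h)=h_1\cos\phi-h_2\sin\phi$.

Let $\Theta$ be a smooth odd function on $\T$, supported in $\{|\cos\phi|\leq\tau\}$, with $|\Theta|\leq C/\tau$ and $\int_\T\Theta(\phi)\sin\phi\,d\phi=\pi$. The function $\sin\phi-\Theta(\phi)$ is orthogonal to $e^{\pm i\phi}$. So there is a real periodic function $\Psi$ with $\Psi''+\Psi=\sin\phi-\Theta$ and $\|\Psi\|_{C^2}\leq C/\tau$. Let $\kappa=\kappa_0(|a|/\tau)$, where $\kappa_0\in C^\infty(\R;[0,1])$ vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. We set
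$$
u=\Re(e^{iny}\varrho a)+\frac2n\,\kappa h_2\Psi(\phi).
$$
Applying $\cP$ to the last term gives $\kappa h_2(\Psi''+\Psi)(\phi)+O(B^*/n)$. Hence
\begin{gather*}
\cP u=(1-\kappa)\Re(e^{iny}h)+\kappa h_1\cos\phi-\kappa h_2\Theta(\phi)+O(B^*/n),\\
|u|\leq|\Re(e^{iny}a)|+O(B^*/n).
\end{gather*}
Let $Z=\{|a|>\tau,\ |\cos\phi|\leq\tau\}$. The last two lines imply
$$
|u||\cP u|\leq2\tau|h|+|\Re(\bar ah)|+CB|h|\one_Z+O(B^*/n).
$$
Fix $X$. On any $y$-interval of length $2\pi/n$ which meets $\{|a|>\tau\}$, we have $|a|\geq\tau/2$ and $n/2\leq\pa_y\phi\leq2n$, if $A_0$ is large. So the slices of $Z$ at fixed $X$ have measure $O(\tau)$. With~\eqref{e:quadrature} and $|h|\leq B^{C_0}/N$, we conclude that
$$
\int|u||\cP u|\leq C\tau\Lambda B^{C_0+1}+\frac CB\leq\frac CB,\qquad\int|\cP u|^2\leq CN\Lambda\Big(\frac{B^{C_0}}{N\tau}\Big)^2+\frac CB\leq\frac CB .\qedhere
$$
\end{proof}

\subsection{Reflecting a slow wave}

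We now construct a slowly varying wave $v(X)$, which is bent to zero by sources located in two layers. On the support of the sources, it is cancelled by a free wave $w$. What remains outside the layers is bounded, and is cut off with Lemma~\ref{l:cutoff}.

\begin{proof}[Proof of Proposition~\ref{p:flat}]
Let $L$ be a large even integer and $\delta=L^{-1/6}$. Let $A\geq14$ be an absolute constant, which is fixed in Step~4.

\step{Step 1: choice of the parameters.}
For $1\leq j\leq17$ and $s\in\{-1,0,1\}$, set $m_{js}=j^2L^6+jsL^2$. Then
\begin{equation}\label{e:sqrt}
\sqrt{m_{js}}=jL^3+\frac s{2L}+O(L^{-5}).
\end{equation}
By Dirichlet's theorem on simultaneous approximation of $51$ numbers, there is an integer multiple $R$ of $L^A$ such that
\begin{equation}\label{e:dirichlet}
L^A\leq R\leq L^{A+102},\qquad\dist(R\sqrt{m_{js}},2\pi\Z)\leq2\pi L^{-2}\quad\text{for all }j,s .
\end{equation}
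Let $n$ be the smallest integer such that $n\geq9R^2/|J|^2$ and $n\equiv L^2/4$ modulo $L^2$.

\step{Step 2: the source and the slow wave.}
Let $\Theta\geq0$ be the $2\pi$-periodization of a fixed smooth bump function rescaled to $(-\delta,\delta)$, normalized to have mean value $1$. Then $\Theta=O(\delta^{-1})$, and the sum of the absolute values of its Fourier coefficients is $O(\delta^{-1})$. We set
\begin{gather*}
v_0(X)=2L\Big(1-\cos\frac X{2L}\Big),\qquad p(X)=\one_{[0,\pi L]}(X)\,v_0''(X)\,\Theta(L^3X)\geq0,\\
Y(y)=c_L\,\Theta(L^6y)\,\Theta(L^2y)=\sum_{m\in L^2\Z}Y_me^{-imy}.
\end{gather*}
Here $c_L=1+o(1)$ is chosen so that $Y_0=1$. We have $\sum_m|Y_m|=O(\delta^{-2})$. Since $\Theta-1$ has a bounded primitive, an integration by parts gives
\begin{equation}\label{e:p}
\int p=1+O(L^{-4}),\qquad\int_0^X(X-X')p(X')\,dX'=v_0(X)+O(L^{-3})\ \text{ on }[0,\pi L].
\end{equation}
We also set $\tilde p(X)=p(X)+p(2R-X)$.

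By the intermediate value theorem, there is $\nu\in\big[\frac\pi{2R},\frac\pi{2(R-\pi L)}\big]$ such that $\int\cos(\nu(R-X))p(X)\,dX=0$. This fixes $k$ and $\cS$. For $X\leq R$, we define
$$
v(X)=\frac1\nu\int_{-\infty}^X\sin(\nu(X-X'))\,p(X')\,dX' .
$$
As $v'(R)=0$, the extension of $v$ which is even about $X=R$ solves $v''+\nu^2v=\tilde p$. It vanishes outside $[0,2R]$, and $v\geq R/C$ on $[R/2,R]$. By~\eqref{e:p}, $v=v_0+O(L^{-3})$ on $[0,\pi L]$.

\step{Step 3: the fast waves.}
On functions of the form $f(X)e^{-imy}$, the operator $\cS$ acts as $\pa_X^2+\mu_m$, where $\mu_m=\frac{m(2n-m)}{2n}+\nu^2$. If $m\in L^2\Z\setminus\{0\}$, then both $|m|$ and $|2n-m|$ are at least $L^2/2$, and one of them is at least $n$. Hence $L^2/8\leq|\mu_m|\leq2m^2$. Taking square roots with nonnegative imaginary part, we set
$$
z(X,y)=\sum_{m\in L^2\Z\setminus\{0\}}Y_me^{-imy}\int\frac{e^{i\sqrt{\mu_m}|X-X'|}}{2i\sqrt{\mu_m}}\,\tilde p(X')\,dX' .
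$$
Then $\cS z=\tilde p\,(Y-1)$ and $|z|\leq CL^{-1}\delta^{-2}\leq CL^{-1/2}$.

Next, let $c_j=(-1)^{j-1}\binom{17}j$, so that
\begin{equation}\label{e:differences}
\sum_{j=1}^{17}c_jQ(j)=Q(0)\quad\text{for every polynomial $Q$ of degree at most }16.
\end{equation}
With $d_0=-2L$ and $d_{\pm1}=L$, we define
$$
w(X,y)=\sum_{j,s}c_jd_s\cos\big(\sqrt{\mu_{m_{js}}}\,(X-R)\big)\,e^{-im_{js}y}.
$$
Then $\cS w=0$ and $|w|\leq CL$. The function $a=v+z+w$ is even about $X=R$, and satisfies $\cS a=\tilde p\,Y$. We claim that
\begin{equation}\label{e:small}
|a|\leq CL^{-1/2}\quad\text{on the support of }\tilde p\,Y .
\end{equation}

By symmetry, we may assume that $X\in[0,\pi L]$. On the support of $pY$, the numbers $L^3X$, $L^6y$ and $L^2y$ are congruent modulo $2\pi$ to numbers $\theta_1,\theta_2,\theta_3\in[-\delta,\delta]$. Since $n\geq R^2$ and $R\geq L^{14}$, we have
$$
R\,\big|\sqrt{\mu_{m_{js}}}-\sqrt{m_{js}}\big|\leq CL^{12}/R\leq CL^{-2}.
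$$
Together with~\eqref{e:sqrt} and~\eqref{e:dirichlet}, this gives
$$
w=\sum_sd_s\sum_jc_j\cos\Big(j\theta_1+\frac{sX}{2L}\Big)e^{-i(j^2\theta_2+js\theta_3)}+O(L^{-1}).
$$
We expand each term in $(\theta_1,\theta_2,\theta_3)$ up to order $8$, keeping $sX/2L$ fixed. The Taylor polynomial has degree at most $16$ in $j$, and it equals $\cos(sX/2L)$ at $j=0$. By~\eqref{e:differences},
$$
w=\sum_sd_s\cos\frac{sX}{2L}+O(L\delta^9)=-v_0(X)+O(L^{-1/2}).
$$
This proves~\eqref{e:small}.

\step{Step 4: conclusion.}
On $[0,2R]\times\T$, we set $u=\Re(e^{iny}a)$, so that $\cP u=\cos(ny)\,\tilde p\,Y$. We have $\int\tilde p\,Y\leq C$ and $\tilde p\,Y\leq CL^{-1}\delta^{-3}=CL^{-1/2}$. By~\eqref{e:small}, this region contributes $O(L^{-1/2})$ to $\cC(u)$.

For $X\leq0$, the function $a=z+w$ is a smooth solution of $\cS a=0$. Its derivatives of order at most $4$ are bounded by $CL^{25}+C\sum_m|Y_m|m^4$, hence by $B=L^{A_1}$ for an absolute integer $A_1\geq1$ which does not depend on $A$. We now fix an integer $A\geq A_0A_1+14$, so that $n\geq R\geq2B^{A_0}$. We extend $u$ to $X\leq0$ by Lemma~\ref{l:cutoff}, and to $X\geq2R$ by symmetry. The resulting real function belongs to $H^2$, is supported in an $X$-interval of length $3R$, and satisfies
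$$
\cC(u)\leq CL^{-1/2},\qquad\int|u|^2\,dX\,dy\geq R^3/C .
$$
The second bound holds because $u=v\cos(ny)+O(L)$ on $[R/2,R]$.

In the variable $x_1$, the support has length $3R/\sqrt{2n}<|J|$, so a translate of $u$ has compact support in $J\times\T$. The left-hand side of~\eqref{e:cost}, divided by $\|u\|^2$, is at most
$$
CnR^{-3}L^{-1/2}\leq C_J\,k^{-1/2}L^{-1/2}.
$$
Finally, $k\leq C_JL^{2A+204}$ and $k\to+\infty$ with $L$. Hence any $\gamma_0<1/(4A+408)$ is admissible.
\end{proof}

\subsection{End of the proof of Theorem~\ref{t:flat}}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
Let $J_j=(2^{-j},2^{1-j})$ for $j\geq1$, and let $\gamma=\gamma_0/2$. We apply Proposition~\ref{p:flat} on $J_j$. This gives $k_j$, a function $u_j$ with $\|u_j\|=1$, and $F_j=(\Delta+k_j^2)u_j$. We take $k_j$ so large that $k_j^\gamma\geq128j$, and write $\eps_j=k_j^{-1/2-2\gamma}$.

Set $\beta_j=|F_j|/(|F_j|+k_j|u_j|)$ where $F_j\neq0$, and $\beta_j=0$ elsewhere. By~\eqref{e:cost},
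$$
k_j\int\beta_j|u_j|^2+\frac1{k_j}\int_{F_j\neq0}\frac{|F_j|^2}{\beta_j}\leq2\eps_j .
$$
We mollify $\beta_j+\eps_j/k_j$, and multiply the result by a cutoff function supported in $J_j\times\T$ and equal to $1$ on $\supp u_j$. By dominated convergence, we obtain $b_j\in C_c^0(J_j\times\T;[0,2])$, positive on $\supp u_j$, such that
$$
k_j\int b_j|u_j|^2+\frac1{k_j}\int_{\supp u_j}\frac{|F_j|^2}{b_j}\leq4\eps_j .
$$
Let $b_*\in C_c^\infty((2,5);\R_+)$ be equal to $1$ on $[3,4]$, and define
$$
b(x)=b_*(x_1)+\sum_{j\geq1}\frac1j\,b_j(x).
$$
This function is continuous, and equals $b_j/j$ on $\supp u_j$. We write $F_j=\sqrt b\,h_j$, with $h_j=0$ outside $\supp u_j$. Then
$$
k_j^2\|\sqrt b\,u_j\|^2+\|h_j\|^2\leq4jk_j\eps_j\leq\frac{k_j^2}{32T_j},\qquad T_j=k_j^{3/2+\gamma}.
$$
Proposition~\ref{p:transfer}, applied with $f=0$, gives both statements of the theorem.
\end{proof}

\appendix

\section{Two elementary lemmata}\label{s:app}

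\begin{lemma}\label{l:1d}
For $d>0$ there is $C>0$ such that, for all $\mu\in\R$ and $v\in H^2(-d,d)$,
$$
\|v\|_{L^\infty(-d/2,d/2)}\leq C\big(\|v\|_{L^2(-d,d)}+\|v''+\mu v\|_{L^2(-d,d)}\big).
$$
\end{lemma}

\begin{proof}
Let $f=v''+\mu v$. If $\mu\leq1$, we multiply by $\psi^2\bar v$, where $\psi\in C_c^\infty((-d,d))$ equals $1$ on $[-d/2,d/2]$. This gives $\|\psi v'\|\leq C(\|v\|+\|f\|)$, and we conclude by the Sobolev embedding.

If $\mu\geq1$, Duhamel's formula gives $v=\alpha_+e^{i\sqrt\mu t}+\alpha_-e^{-i\sqrt\mu t}+\tilde v$, with $\|\tilde v\|_{L^\infty}\leq C\|f\|$. The Gram matrix of the two exponentials in $L^2(-d,d)$ is bounded below uniformly in $\mu\geq1$. Hence $|\alpha_+|+|\alpha_-|\leq C(\|v\|+\|f\|)$.
\end{proof}

The next lemma is due to Burq and Zworski~\cite{BZ04} and Miller~\cite{Mil}.

\begin{lemma}\label{l:plancherel}
Assume that $\|u\|^2\leq C\|(\Delta_g+\lambda)u\|^2+C\|u\|_{L^2(\omega)}^2$ for all $\lambda\in\R$ and $u\in H^2(M)$. Then the Schr\"odinger equation is observable from $\omega$.
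\end{lemma}

\begin{proof}
Let $u_0\in H^2(M)$, $u=e^{it\Delta_g}u_0$ and $\psi(t)=\one_{[0,T]}(t)\sin(\pi t/T)$. Then $(i\pa_t+\Delta_g)(\psi u)=i\psi'u$, so that $(\Delta_g-\tau)\widehat{\psi u}(\tau)=i\widehat{\psi'u}(\tau)$. We apply the assumption with $\lambda=-\tau$ and integrate in $\tau$. The Plancherel theorem gives
$$
\frac T2\Big(1-\frac{C\pi^2}{T^2}\Big)\|u_0\|^2\leq C\int_0^T\|u(t)\|_{L^2(\omega)}^2\,dt .
$$
It suffices to take $T>\pi\sqrt C$ and to argue by density.
\end{proof}

\end{document}
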